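\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\calclayout
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\chitop}{\chi_{\mathrm{top}}}
\begin{document}
\title{Isogenies of K3 surfaces of a given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study dominant rational maps from K3 or abelian surfaces onto complex projective K3 surfaces, without assuming that they are Galois. We prove that an indecomposable map of degree $d$ comes from a symplectic group action, or respects genus-one fibrations, or lies in one of finitely many algebraic families depending only on $d$. It follows that a K3 surface receives only finitely many indecomposable maps of each degree, up to automorphisms. It also follows that every map of degree $d$ between K3 surfaces is defined over an extension of bounded degree of any field of definition of its target. We show that the third case occurs, by constructing a map of degree six with monodromy group $S_6$ between K3 surfaces of Picard rank 18.
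\end{abstract}
\maketitle

In \cite{BCMS}, Braeger, Clingher, Malmendier and Spatig connected three families of K3 surfaces of Picard rank 18 by explicit dominant rational maps, extending a construction of van Geemen and Top \cite{vGT}. Their maps are built from double covers, and they account for isomorphisms between the transcendental Galois representations of the three families. Behind such examples stands a question that goes back to Shafarevich \cite{Sh}; see \cite{Ma}. Suppose that the rational transcendental Hodge structures of two K3 surfaces are isometric up to scaling. Is there a dominant rational map from one surface to the other?

Much is known if maps are replaced by algebraic correspondences. Hodge isometries are algebraic by Buskin \cite{Bu} and Huybrechts \cite{Hu19}, and the preprint \cite{OAI} announces the Hodge conjecture for all products of K3 surfaces. Much less is known about maps. Inose \cite{In} answered the question affirmatively in Picard rank 20, and Ma \cite{Ma} did so for targets dominated by a Kummer surface. Nikulin \cite{Ni91} studied compositions of double covers. Boissi\`ere, Sarti and Veniani \cite{BSV} examined the effect of maps of prime degree on transcendental lattices, and Dedieu \cite{De} found numerical constraints on self-maps in Picard rank one. Galois maps are covered by the classification of finite symplectic group actions \cite{Ni79,Muk,Fu}. We know of no comparable result for maps that are not Galois. All examples that we have found in the literature are compositions of maps of two kinds: those that come from symplectic group actions and those that respect genus-one fibrations.

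This article proves that, in each degree, there are at most finitely many further families of building blocks. It also exhibits one of them.

We fix some terminology. Surfaces are projective and defined over $\C$, unless another field is named. An \emph{isogeny} is a dominant rational map $f\colon X\dashrightarrow Y$ from a K3 or abelian surface $X$ to a K3 surface $Y$. Its \emph{branch curves} are the irreducible curves of $Y$ along which the extension $\C(X)/\C(Y)$ ramifies. Its \emph{Galois closure} and \emph{monodromy group} are those of this extension. An isogeny of degree $d\ge2$ is \emph{indecomposable} if the extension has no proper intermediate field, that is, if the monodromy group is a primitive subgroup of $S_d$. Every intermediate surface has Kodaira dimension zero and $p_g=1$, so it is birational to a K3 or abelian surface. In particular, each isogeny of degree at least two between K3 surfaces is a composition of indecomposable isogenies between K3 surfaces.

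Our principal theorem makes no assumption on Picard ranks, on polarizations, or on the singularities of the branch curves.

\begin{theorem}\label{thm:main}
Let $f\colon X\dashrightarrow Y$ be an indecomposable isogeny of degree $d$. Then $f$ has at most $12d$ branch curves, and any two of them, distinct or not, satisfy
\[
 R\cdot R'\ \le\ 444\,d^4 .
\]
Moreover, one of the following holds.
\begin{enumerate}
\item There are a K3 or abelian surface $S$ and finite groups $G_1\subset G$ of symplectic automorphisms of $S$ such that $f$ is birationally equivalent to $S/G_1\to S/G$.
\item There are genus-one fibrations on $X$ and $Y$ such that $f$ maps fibers to fibers.
\item The Galois closure of $f$ is of general type, and $f$ lies in one of finitely many algebraic families that depend only on $d$.
\end{enumerate}
\end{theorem}

The finiteness in (3) has the following meaning. The surfaces $X$ and $Y$ have birational projective models such that the dimensions of the ambient spaces and the degree of the graph of $f$ are bounded in terms of $d$. The graphs therefore lie in finitely many Chow varieties. We call an indecomposable isogeny \emph{sporadic} if its Galois closure is of general type. This condition excludes both (1) and (2). Sporadic isogenies exist:

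\begin{theorem}\label{thm:example}
The affine surfaces
\begin{equation}\label{eq:XY}
 z^2=(25s-1)^2(3s+5)\,v^5+4s,\qquad\qquad w^2=t(t-1)^2\,u^5+t
\end{equation}
are birational to K3 surfaces $X$ and $Y$ of Picard rank 18. With $P=5s^3+45s^2+15s-1$, the formulas
\begin{equation}\label{eq:map}
 t=\frac{P^2}{64\,s^3(3s+5)^2},\qquad u=\frac{4s(3s+5)\,v}{(s-1)^2},\qquad w=\frac{P\,z}{16\,s^2(3s+5)}
\end{equation}
define a sporadic isogeny $X\dashrightarrow Y$ of degree six with monodromy group $S_6$.
\end{theorem}

Theorem~\ref{thm:main} yields K3 analogues of two facts that, for abelian varieties, follow from the finiteness of the $d$-torsion. A K3 surface receives only finitely many indecomposable isogenies of degree $d$, up to automorphisms (Theorem~\ref{thm:finite}). An isogeny of degree $d$ from a K3 surface onto a K3 surface over a field $k\subset\C$ is defined over an extension of $k$ whose degree is bounded in terms of $d$ alone (Theorem~\ref{thm:field}).

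Our bounds depend on $d$. They do not settle Shafarevich's question, although they show that the degree of an isogeny cannot be controlled by the Hodge isometry (Corollary~\ref{cor:FM}). Nor do they settle the conjecture, stated in \cite{De}, that a very general K3 surface has no rational self-map of degree greater than one. Proofs of that conjecture are claimed in \cite{Ch} and \cite{KK}, but it is listed as open in \cite[Problem~8]{JS}; see also Remark~\ref{rem:KK}. We use no result of \cite{Ch}, \cite{KK} or \cite{OAI}.

The proof applies the Hodge index theorem on the Galois closure. Using this theorem on a covering surface to constrain a branch curve is an idea of Nori \cite{No}, and Kulikov \cite{Ku} applied it to fiber products of generic covers of the plane. Two features are new here. We allow arbitrary singularities by continuing a local deck transformation along a whole ramification curve. We allow arbitrary primitive monodromy by chaining together negative definite subspaces along a graph on the sheets.

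The paper is arranged in four sections. Section~\ref{sec:ram} bounds the number of ramification curves of an isogeny and measures how far they are from being immersed in the target. Section~\ref{sec:hodge} bounds the intersection numbers of the branch curves; see Theorem~\ref{thm:bound}. Section~\ref{sec:given} completes the proof of Theorem~\ref{thm:main} and derives its consequences. Section~\ref{sec:example} proves Theorem~\ref{thm:example}.

\section{Ramification curves of an isogeny}\label{sec:ram}

\subsection{Intersection numbers on normal surfaces}
We use Mumford's rational intersection product for Weil divisors on a normal projective surface $Z$; see \cite{Mum,Sa}. Let $N(Z)$ be the real vector space of Weil divisors modulo numerical equivalence. The following properties are standard.
\begin{itemize}
\item[(I1)] The product on $N(Z)$ is nondegenerate and has exactly one positive eigenvalue. Distinct irreducible curves have nonnegative intersection number.
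\item[(I2)] For a finite surjective morphism $r\colon Z'\to Z$ one has $r^*D\cdot D'=D\cdot r_*D'$ and $r_*r^*D=\deg(r)D$. If $r$ is Galois with group $G$, then $r^*r_*D'=\sum_{\tau\in G}\tau D'$.
\item[(I3)] If a birational morphism $\nu\colon Z'\to Z$ does not contract the irreducible curve $C$, then $\nu(C)^2\ge C^2$.
\end{itemize}
Property (I3) holds because $\nu^*\nu(C)-C$ is effective and exceptional. By (I1), the curves contracted by a surjective morphism from $Z$ to a projective surface span a negative definite subspace of $N(Z)$, since they are orthogonal to the pullback of an ample class.

\subsection{The normalized graph}
Let $f\colon X\dashrightarrow Y$ be an isogeny of degree $d\ge2$. Let $\gamma\colon\Gamma\to Y$ be the normalization of $Y$ in $\C(X)$, and let $\widetilde X$ be the minimal resolution of $\Gamma$. Since $X$ is the unique minimal model of $\widetilde X$, there are morphisms
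\[
 X\ \overset{\pi}{\longleftarrow}\ \widetilde X\ \overset{g}{\longrightarrow}\ Y ,
\]
where $\pi$ is a composition of blow-ups of points. We denote the number of these blow-ups by $n$. A \emph{ramification curve} is an irreducible curve $E\subset\Gamma$ along which $\gamma$ has ramification index $e_E\ge2$. We write $\widetilde E$ for its strict transform on $\widetilde X$, and $m_E$ for the degree of $E\to\gamma(E)$. The branch curves are the curves $\gamma(E)$, and $B$ denotes their union. By purity of the branch locus, $\gamma$ is \'etale over $Y\setminus B$. Since $Y$ is simply connected, $B$ is not empty.

The first part of the next lemma is well known; compare \cite{De}.

\begin{lemma}\label{lem:basic}
The morphism $\pi$ factors through a morphism $\Gamma\to X$ whose exceptional curves are exactly the ramification curves. In particular, every branch curve is rational. Moreover, $n\le\sum_E(e_E-1)$.
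\end{lemma}
\begin{proof}
Choose nonzero holomorphic two-forms with $g^*\omega_Y=\pi^*\omega_X$, and let $K$ be the divisor of this form. Its support is the exceptional locus of $\pi$, which is a disjoint union of trees of smooth rational curves with normal crossings. Locally, $K$ is also the divisor of the Jacobian determinant of $g$. Hence every curve contracted by $g$ is contracted by $\pi$, and $\pi$ factors through $\Gamma$. A curve that is not contracted by $g$ and has ramification index $e$ occurs in $K$ with coefficient $e-1$. This gives the first assertion.

Each of the $n$ blown-up points belongs to a chain of infinitely near points whose last member gives an exceptional $(-1)$-curve of $\widetilde X$. The coefficient of this curve in $K$ is at least the length of the chain. As $\widetilde X\to\Gamma$ is a minimal resolution, the curve is $\widetilde E$ for some ramification curve $E$. The inequality follows.
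\end{proof}

\subsection{Bounds from Euler characteristics}
The topological Euler characteristic controls the ramification indices.

\begin{proposition}\label{prop:euler}
One has $\sum_Ee_E\le24d$. Thus $n\le24d$, and there are at most $12d$ ramification curves.
\end{proposition}
\begin{proof}
Let $N$ be the number of ramification curves. The morphism $\widetilde X\to\Gamma$ contracts subtrees of the exceptional locus of $\pi$, with $n-N$ components in all. Therefore $\chitop(\Gamma)=\chitop(X)+N$, and each ramification curve is homeomorphic to $\PP^1$. Form the incidence graph whose vertices are the ramification curves and the points that lie on at least two of them. It is a forest. Root each of its trees at a curve. If $E$ is a root, put $E^\circ=E$. Otherwise let $E^\circ$ be $E$ with its parent point removed. The sets $E^\circ$ partition the union of the ramification curves, and $\chitop(E^\circ)\ge1$.

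Let $\delta(x)$ be the local degree of $\gamma$ at $x\in\Gamma$. It equals $1$ away from the ramification curves. It equals $e_E$ at all but finitely many points of $E$, and it is at least $e_E$ at the remaining ones. Its sum over each fiber of $\gamma$ is $d$. Integration with respect to the Euler characteristic gives
\[
 24d-\chitop(X)-N\ =\ \int_\Gamma(\delta-1)\,d\chitop\ \ge\ \sum_E(e_E-1)\,\chitop(E^\circ)\ \ge\ \sum_Ee_E-N .
\]
Since $\chitop(X)\ge0$, the first claim follows. The others follow from Lemma~\ref{lem:basic} and $e_E\ge2$.
\end{proof}

Fix a ramification curve $E$. For $x\in\widetilde E$, let $\mu_x-1$ be the order of vanishing at $x$ of the differential of $g|_{\widetilde E}\colon\PP^1\to Y$. The holomorphic Euler characteristic controls these numbers.

\begin{proposition}\label{prop:cusps}
One has $\sum_{x\in\widetilde E}(\mu_x-1)<24d$.
\end{proposition}
\begin{proof}
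The bundle $\mathcal F=g^*\Omega^1_Y$ has $c_1=0$ and $c_2=24d$. By the Riemann--Roch theorem,
\[
 \chi(\Omega^1_X)-\chi(\mathcal F)=24d-\chitop(X)\le24d .
\]
The sheaf $\pi_*\mathcal F$ is a subsheaf of finite colength of $\pi_*\Omega^1_{\widetilde X}=\Omega_X^1$. Hence
\[
 \operatorname{length}R^1\pi_*\mathcal F=\chi(\pi_*\mathcal F)-\chi(\mathcal F)\le24d .
\]
The image of $\mathcal F\to\Omega^1_{\widetilde E}$ is a line bundle $\mathcal L$ on $\widetilde E$ of degree $-2-\sum(\mu_x-1)$. Because $R^2\pi_*$ vanishes, $R^1\pi_*\mathcal F$ surjects onto $H^1(\widetilde E,\mathcal L)$, which has dimension $1+\sum(\mu_x-1)$.
\end{proof}

\section{Branch curves and the Galois closure}\label{sec:hodge}

\subsection{Deck transformations along a ramification curve}
Near a general point of a ramification curve, $g$ is a cyclic cover. We show that its deck transformation extends along the whole curve after a bounded number of blow-ups.

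\begin{lemma}\label{lem:deck}
Let $E$ be a ramification curve. There is a sequence of blow-ups $\widehat X\to\widetilde X$ with the following properties.
\begin{enumerate}
\item The strict transform $\widehat E$ of $\widetilde E$ satisfies $\widehat E^2\ge-96d$.
\item On a connected analytic neighborhood $U$ of $\widehat E$ there is a holomorphic map $\sigma\colon U\to\widehat X$ over $Y$ that fixes $\widehat E$ pointwise and is not the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $e=e_E$. Let $x\in\widetilde E$ and $\mu=\mu_x$. Choose coordinates $(z,w)$ centered at $x$ such that $\widetilde E=\{z=0\}$ and such that the other component of $K$ through $x$, if there is one, is $\{w=0\}$. Choose coordinates centered at $g(x)$ such that $g=(g_1,g_2)$ and $g_1(0,w)$ vanishes to order exactly $\mu$. Then, for some $a\ge0$,
\[
 dg_1\wedge dg_2=(\text{unit})\,z^{e-1}w^a\,dz\wedge dw .
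\]
Put $s_x=0$ if $a=0$ and $\mu=1$, and put $s_x=\mu$ otherwise. Blow up $s_x$ times, each time at the point over $x$ of the strict transform of $\widetilde E$. At the resulting point of $\widehat E$ we have coordinates $(\zeta,w)$ with $z=\zeta w^{s_x}$ and $\widehat E=\{\zeta=0\}$.

There is a function $y$ such that $(\zeta,y)$ are coordinates at this point and $g_1=y^\mu$. If $s_x=0$, take $y=g_1$. If $s_x=\mu$, then $g_1=g_1(0,w)+z\,h(z,w)$ is $w^\mu$ times a unit, so $y$ can be taken to be $w$ times a unit. In both cases the formula for the Jacobian becomes
\[
 \partial g_2/\partial\zeta=(\text{unit})\,\zeta^{e-1}y^b,\qquad b=es_x+a-\mu+1\ge0 .
\]
Integrating, we find $g_2=\varphi(y)+(\text{unit})\,\zeta^ey^b$. We absorb an $e$-th root of the unit into $\zeta$ and obtain coordinates $(\xi,y)$ in which
\[
 g=\big(y^\mu,\ \varphi(y)+\xi^ey^b\big).
\]
Thus $(\xi,y)\mapsto(\exp(2\pi i/e)\,\xi,\,y)$ is a local automorphism over $Y$ that fixes $\widehat E$ pointwise.

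At a general point of $\widehat E$, such an automorphism is determined by its action on the normal line. Hence the local automorphisms agree near $\widehat E$ and glue to the required map $\sigma$.

We have $\widetilde E^2\ge-n$, and fewer than $n$ points of $\widetilde E$ have $a>0$. Also $\mu\le2(\mu-1)$ when $\mu\ge2$. Propositions~\ref{prop:euler} and~\ref{prop:cusps} now give
\[
 -\widehat E^2=-\widetilde E^2+\sum_xs_x\ \le\ 2n+2\sum_x(\mu_x-1)\ \le\ 96d. \qedhere
\]
\end{proof}

The graph of $\sigma$ singles out a curve on a component of the fiber product.

\begin{proposition}\label{prop:curve}
Let $E$ be a ramification curve. There is an irreducible component of $\Gamma\times_Y\Gamma$, dominating $Y$ and different from the diagonal, whose normalization $Z$ contains an irreducible curve $\overline E$ such that
\begin{enumerate}
\item both projections $p_1,p_2\colon Z\to\Gamma$ map $\overline E$ birationally onto $E$,
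\item $\overline E{}^2\ge-96d$.
\end{enumerate}
\end{proposition}
\begin{proof}
The graph of $\sigma$ lies in a two-dimensional irreducible component of $\widehat X\times_Y\widehat X$. This component dominates $Y$ and is not the diagonal. Let $\widehat Z$ be its normalization. Since $U$ is normal, the graph lifts to a holomorphic section over $U$ of the first projection $\widehat Z\to\widehat X$. The image of the section is a closed two-dimensional analytic subset of the preimage of $U$. As $\widehat Z$ is normal, it is a connected component of that preimage. So $\widehat Z$ contains a copy of $U$ as an open subset, and in it a copy of $\widehat E$ with the same self-intersection.

Let $\widehat Z\to Z\to Y$ be the Stein factorization. Then $Z$ is the normalization of the corresponding component of $\Gamma\times_Y\Gamma$. Let $\overline E\subset Z$ be the image of the copy of $\widehat E$. Statement (1) holds because $\sigma$ fixes $\widehat E$ pointwise, and (2) follows from (I3).
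\end{proof}

\subsection{The Hodge index theorem}
The next lemma isolates the linear algebra.

\begin{lemma}\label{lem:linear}
Let $V$ be a nondegenerate real quadratic space with exactly one positive eigenvalue. Let a finite group $G$ act on $V$ by isometries fixing a vector $h$ with $h^2=1$. Let $G$ act transitively on a set $\Omega$, and let $\mathcal A$ be an orbit of ordered pairs of distinct elements of $\Omega$. Suppose that the undirected graph on $\Omega$ defined by $\mathcal A$ is connected, of diameter $\Delta$. Let $(D_a)_{a\in\mathcal A}$ be a $G$-equivariant family in $V$ such that
\begin{enumerate}
\item the average of the $D_a$ is $\alpha h$ with $\alpha>0$,
\item for each $i\in\Omega$, the $D_a$ for which $i$ is an entry of $a$ span a negative definite subspace $N_i$.
\end{enumerate}
Then $\alpha^2<2\Delta^2\,(-D_a^2)$.
\end{lemma}
\begin{proof}
The orthogonal complement $V^0$ of the invariant subspace $V^G$ is negative definite. We regard it as a Euclidean space with inner product $\langle x,x'\rangle=-x\cdot x'$. Averaging over $G$ is the orthogonal projection onto $V^G$, so $D_a=\alpha h+w_a$ with $w_a\in V^0$. Put $s=-D_a^2>0$. Then $|w_a|^2=\alpha^2+s$.

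Let $h_i$ be the orthogonal projection of $h$ onto $N_i^\perp$. It lies in $\R h\oplus V^0$, and $h_i\cdot h=h_i^2\ge1$. Hence $h_i/h_i^2=h+u_i$ with $u_i\in V^0$. This vector has positive square, so $|u_i|<1$. The family $(u_i)$ is equivariant. Therefore $\rho=|u_i|$ does not depend on $i$, and $\sum_iu_i\in V^G\cap V^0$ is zero.

For $a=(i,j)$, the vector $D_a$ is orthogonal to $h+u_i$ and to $h+u_j$. That is,
\[
 \langle w_a,u_i\rangle=\langle w_a,u_j\rangle=\alpha .
\]
In particular $\rho>0$, and $u_i$ and $u_j$ have the same component $t=\alpha/|w_a|$ in the direction of $w_a$. It follows that
\[
 |u_i-u_j|^2\ \le\ 4(\rho^2-t^2)\ \le\ 4\rho^2(1-t^2)\ =\ \frac{4\rho^2s}{\alpha^2+s}\,.
\]
Since the $u_i$ sum to zero, two of them have negative inner product, and the square of their distance exceeds $2\rho^2$. Their indices are joined by a path of length at most $\Delta$. The triangle inequality gives $2\rho^2\le4\Delta^2\rho^2s/(\alpha^2+s)$, which proves the lemma.
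\end{proof}

We can now bound the intersection numbers of the branch curves.

\begin{theorem}\label{thm:bound}
Let $f$ be an indecomposable isogeny of degree $d$. Let $E,E'$ be ramification curves with images $R,R'$ in $Y$. Then
\[
 m_E^2\,R^2<432\,d^4,\qquad m_Em_{E'}\,R\cdot R'\le444\,d^4 .
\]
\end{theorem}
\begin{proof}
Let $q\colon W\to Y$ be the normalization of $Y$ in the Galois closure, and let $G$ be the monodromy group. Let $V$ be the space $N(W)$, with the intersection product divided by $|G|$. Then $q^*\colon N(Y)\to V$ preserves products. The $d$ morphisms $q_i\colon W\to\Gamma$ over $Y$ are indexed by a set $\Omega$ on which $G$ acts primitively. Let $V_i\subset V$ be spanned by the curves that $q_i$ maps to ramification curves. By Lemma~\ref{lem:basic}, these are contracted by the composition of $q_i$ with $\Gamma\to X$. So $V_i$ is negative definite.

For the first inequality we may assume $R^2>0$. Take $Z$ and $\overline E$ as in Proposition~\ref{prop:curve}, and put $k=\deg p_1$. There are $dk$ morphisms $r\colon W\to Z$ over $Y$. Each is determined by the pair $a=(i,j)$ for which $p_1r=q_i$ and $p_2r=q_j$, and we denote it by $r_a$. These pairs have distinct entries and form a single $G$-orbit $\mathcal A$. Every $i\in\Omega$ is the first entry of exactly $k$ of them. Put
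\[
 D_a=r_a^*\overline E .
\]
By Proposition~\ref{prop:curve}(1), $D_{(i,j)}$ lies in $V_i\cap V_j$. By (I2),
\[
 -D_a^2=-\frac{\overline E{}^2}{dk}\le\frac{96d}{dk},\qquad\qquad \frac1{dk}\sum_{a\in\mathcal A}D_a=\frac{m_E}{dk}\,q^*R .
\]

The connected components of the graph defined by $\mathcal A$ are blocks for $G$ with more than one element. Since $G$ is primitive, the graph is connected. Let $\Delta$ be its diameter. Take every third vertex on a shortest path of length $\Delta$. This gives more than $\Delta/3$ vertices whose closed neighborhoods are disjoint and have at least $k+1$ elements each. Hence $\Delta<3d/(k+1)$, and so $k\Delta^2<9d^2/4$.

Now apply Lemma~\ref{lem:linear} with $h=q^*R/\sqrt{R^2}$ and $\alpha=m_E\sqrt{R^2}/(dk)$. It gives
\[
 m_E^2R^2\ <\ 2\Delta^2\cdot dk\cdot96d\ <\ 432\,d^4 .
\]

For the second inequality, fix $i\in\Omega$. The space $V^G$ contains an ample class, so its orthogonal complement $V^0$ is again negative definite. We have
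\[
 q_i^*E=\frac{m_E}{d}\,q^*R+v,\qquad q_i^*E'=\frac{m_{E'}}{d}\,q^*R'+v',\qquad v,v'\in V^0 .
\]
By (I2) and (I3), both $q_i^*E$ and $q_i^*E'$ have square at least $-n/d$. Together with the first inequality, this shows that $-v^2$ and $-v'^2$ are at most $(432d^4+nd)/d^2$. The Cauchy--Schwarz inequality in $V_i$ and in $V^0$ yields
\[
 m_Em_{E'}\,R\cdot R'=d^2\big(q_i^*E\cdot q_i^*E'-v\cdot v'\big)\le432\,d^4+2nd .
\]
Finally, $2nd\le48d^2\le12d^4$.
\end{proof}

\section{Isogenies of a given degree}\label{sec:given}
In this section, \emph{bounded} means bounded in terms of $d$ alone. Standard facts about K3 surfaces can be found in \cite{Hu16}. We use in particular that, for a nef and big divisor $H$ on a K3 surface, the system $|3H|$ defines a birational morphism onto a normal surface that contracts exactly the curves orthogonal to $H$ \cite{SD}. On an abelian surface, a nef and big $H$ is ample and $3H$ is very ample.

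\subsection{The three types of indecomposable isogenies}
Let $R_1,\dots,R_l$ be the branch curves of an indecomposable isogeny $f$ of degree $d$, and let $Q=(R_i\cdot R_j)$. By Proposition~\ref{prop:euler} and Theorem~\ref{thm:bound}, we have $l\le12d$, and the entries of $Q$ lie between $-2$ and $444d^4$. So only finitely many matrices $Q$ occur for a given $d$. The following result completes the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:types}
Statement \textup{(1)} of Theorem~\ref{thm:main} holds if $Q$ is negative definite. Statement \textup{(2)} holds if the largest eigenvalue of $Q$ is zero. Statement \textup{(3)} holds if $Q$ has a positive eigenvalue. In this last case, $Y$ carries a nef and big divisor $H$ such that $H^2$ and all $H\cdot R_i$ are bounded.
\end{theorem}
\begin{proof}
Suppose that $Q$ is negative definite. Then $B$ is a configuration of $(-2)$-curves that contracts to rational double points on a surface $\overline Y$. The normalization of $\overline Y$ in the Galois closure is \'etale over the smooth locus of $\overline Y$. Its singularities are therefore quotients by finite subgroups of $\mathrm{SL}_2(\C)$. On its minimal resolution $S$, the pullback of $\omega_Y$ has no zeros. So $S$ is a K3 or abelian surface on which the monodromy group $G$ acts symplectically. We take for $G_1$ the subgroup fixing $\C(X)$.

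The off-diagonal entries of $Q$ are nonnegative. By the Perron--Frobenius theorem, the largest eigenvalue of $Q$ has an eigenvector $(a_i)$ with all $a_i\ge0$.

If this eigenvalue is zero, we can choose the $a_i$ to be integers. Then $\sum a_iR_i$ is a nonzero nef divisor of square zero that is orthogonal to all $R_i$. It is linearly equivalent to a multiple of the fiber of a genus-one fibration $Y\to\PP^1$, and $B$ is contained in fibers. The composition $\Gamma\to Y\to\PP^1$ contracts the ramification curves. By Lemma~\ref{lem:basic}, it descends to a morphism $X\to\PP^1$. A general fiber of this morphism is an \'etale cover of a smooth curve of genus one. Its Stein factorization is the required fibration on $X$.

Suppose that the eigenvalue is positive. Approximate the positive entries of $(a_i)$ by rational numbers and clear denominators. This gives an effective divisor $H$, supported on $B$, that has positive degree on each of its components. So $H$ is nef and big. Its coefficients can be chosen to depend only on $Q$. Hence $H^2$ and the numbers $H\cdot R_i$ are bounded.

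On a resolution of $W$, the pullback of $\omega_Y$ vanishes along every curve that maps into $B$. Indeed, such a curve is either contracted or, since the cover is Galois, ramified. So the canonical divisor dominates a positive multiple of the pullback of $H$, and $W$ is of general type.

It remains to bound the graph. The divisor $A=\pi_*g^*H$ on $X$ is nef. Let $\mathcal E_1,\dots,\mathcal E_n$ be the total transforms on $\widetilde X$ of the exceptional curves of the blow-ups. Then $K=\sum\mathcal E_j$ and $g^*H=\pi^*A-\sum\beta_j\mathcal E_j$, where $\beta_j=g^*H\cdot\mathcal E_j\ge0$. Thus
\begin{equation}\label{eq:A}
 A^2=d\,H^2+\sum_j\beta_j^2,\qquad\quad \sum_j\beta_j=g^*H\cdot K=\sum_E(e_E-1)\,m_E\;H\cdot\gamma(E).
\end{equation}
By Proposition~\ref{prop:euler} and $m_E\le d$, the number $A^2$ is positive and bounded. The systems $|3A|$ and $|3H|$ define birational models of $X$ and $Y$ in projective spaces of bounded dimension. In the Segre embedding of their product, the graph of $f$ has degree $9(\pi^*A+g^*H)^2=9(3A^2+dH^2)$, which is bounded.
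\end{proof}

We say that $f$ is of \emph{type} (1), (2) or (3) according to the three cases of Theorem~\ref{thm:types}.

\begin{remark}
Under statement \textup{(1)} of Theorem~\ref{thm:main}, the Galois closure is dominated by $S$. Under statement \textup{(2)}, the branch curves lie in fibers, so the Galois closure is covered by curves of genus one. In neither case is it of general type. Hence the isogenies of type \textup{(3)} are exactly the sporadic ones.
\end{remark}

\subsection{K3 surfaces without curves of small self-intersection}
The bounds rule out isogenies of small degree onto many K3 surfaces.

\begin{corollary}\label{cor:small}
Let $f\colon X\dashrightarrow Y$ be any isogeny of degree $d\ge2$.
\begin{enumerate}
\item The surface $Y$ contains a rational curve $R$ with $R^2<432d^4$. In particular, if $\Pic(Y)=\Z H$, then $H^2<432d^4$.
\item If all intersection numbers on $Y$ are divisible by an integer $M>444d^4$, then $Y$ has a genus-one fibration.
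\item If $X$ is a K3 surface with $\Pic(X)=\Z L$, then $L^2<2^{27}d^{10}$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1) and (2), we replace $\C(X)$ by a minimal proper extension of $\C(Y)$ inside it, so that $f$ becomes indecomposable. Then (1) follows from Theorem~\ref{thm:bound}. In (2), the entries of $Q$ are multiples of $M$ between $-2$ and $444d^4$. So $Q=0$, and $f$ is of type (2).

For (3), we make $f$ indecomposable by enlarging $\C(Y)$ instead. The rational transcendental Hodge structure of $X$ is irreducible and contains that of $Y$. So $Y$ has Picard rank one as well. Let $H$ be its ample generator. For $R=\gamma(E)$ we have $m_E\,H\cdot R\le m_E^2R^2<432d^4$. Equation~\eqref{eq:A} gives $L^2\le A^2<432d^5+(24\cdot432\,d^5)^2<2^{27}d^{10}$.
\end{proof}

\begin{corollary}\label{cor:FM}
For every $d_0$ there are K3 surfaces $X$ and $Y$ whose integral transcendental lattices are Hodge isometric, and between which there is no isogeny of degree at most $d_0$.
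\end{corollary}
\begin{proof}
Let $Y$ have Picard rank one and degree $2N$, where $N\ge216d_0^4$ has at least two distinct prime factors. By Oguiso \cite{Og}, $Y$ has a Fourier--Mukai partner $X$ that is not isomorphic to $Y$. The two transcendental lattices are Hodge isometric. There is no isogeny of degree one, because birational K3 surfaces are isomorphic. Corollary~\ref{cor:small}(1) excludes the other degrees.
\end{proof}

\begin{remark}\label{rem:KK}
The main theorem of \cite{KK} asserts that no K3 surface of Picard rank one is the target of an isogeny of degree $d\ge2$. Its proof rests on \cite[Prop.~2.5]{KK}, which says that the image of a general member $C$ of a certain very ample linear system is smooth. The argument given for that proposition does not use the Picard rank. Its conclusion, however, fails for every isogeny of degree $d\ge2$. The curve $C$ maps birationally onto its image, and the Hodge index theorem gives $f(C)^2\ge d\,C^2$, so the arithmetic genus increases. For this reason we do not regard the rank-one statements above as consequences of \cite{KK}.
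\end{remark}

\subsection{Finiteness and fields of definition}
An isogeny onto $Y$ is determined, up to isomorphism of the source, by $B$ and a conjugacy class of subgroups of index $d$ in the finitely generated group $\pi_1(Y\setminus B)$. Since $Y$ is not uniruled, each divisor class contains only finitely many rational curves.

\begin{theorem}\label{thm:finite}
For a given K3 surface $Y$ and a given $d$, there are only finitely many indecomposable isogenies of degree $d$ onto $Y$, up to isomorphisms of the source and automorphisms of $Y$.
\end{theorem}
\begin{proof}
It suffices to show that there are finitely many possibilities for $B$ modulo $\Aut(Y)$. We use Sterk's theorem \cite{St}; see also \cite[Ch.~8]{Hu16}. It provides a rational polyhedral cone $\Pi$ inside the nef cone that meets the $\Aut(Y)$-orbit of every rational nef class. It also says that $\Aut(Y)$ has finitely many orbits on genus-one fibrations, and on nef classes of a given positive square.

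For type (1), the projection of an ample class onto the orthogonal complement of the branch curves is nef and big. After an automorphism, it lies in the relative interior of a face of $\Pi$. The branch curves are nonnegative on $\Pi$, so they are orthogonal to this whole face. There are finitely many faces, and only finitely many curves are orthogonal to a face that contains a big class.

For type (2), the branch curves are components of singular fibers of a genus-one fibration.

For type (3), the class $H$ of Theorem~\ref{thm:types} may be taken from a finite set. Since $H^\perp$ is negative definite, only finitely many classes $R$ have $R^2\ge-2$ and bounded $H\cdot R$.
\end{proof}

For the arithmetic statement we need counts that do not depend on $Y$.

\begin{lemma}\label{lem:count}
For an indecomposable isogeny of degree $d$, the following numbers are bounded:
\begin{enumerate}
\item the number of irreducible rational curves linearly equivalent to a given branch curve $R$,
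\item the number of subgroups of index $d$ in $\pi_1(Y\setminus B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $R^2=-2$, there is one such curve. If $R^2=0$, they are singular fibers of a genus-one fibration, so there are at most $24$. If $R^2>0$, then $|3R|$ maps $Y$ and these curves to a surface and curves of bounded degree in a projective space of bounded dimension. The pairs consisting of a surface and an irreducible rational curve on it, of these degrees, form a constructible subset of a product of Chow varieties. The projection to the first factor has a finite fiber over the image of $Y$. The finite fibers of such a projection have bounded cardinality.

(2) For type (1), let $G'$ be the quotient of $\pi_1(Y\setminus B)$ by the intersection of its subgroups of index $d$. This group is finite. By the first paragraph of the proof of Theorem~\ref{thm:types}, it acts faithfully on a K3 or abelian surface. So $G'$ is a finite subgroup of $\mathrm{GL}_{22}(\Z)$, or an extension of a finite subgroup of $\mathrm{GL}_4(\Z)$ by a group of translations with at most four generators. By Minkowski's bound on finite subgroups of $\mathrm{GL}_r(\Z)$, the group $G'$ has a bounded number of generators. This suffices.

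For the other types, we bound the number of generators of $\pi_1(Y\setminus B)$ itself. For type (2), it is a quotient of the fundamental group of the complement of the singular fibers, which has at most $2+23$ generators. For type (3), let $C\in|3H|$ be general. The Zariski--Lefschetz theorem \cite[Part~II]{GM} shows that $\pi_1(C\setminus B)\to\pi_1(Y\setminus B)$ is surjective. Both the genus of $C$ and $C\cdot B$ are bounded.
\end{proof}

\begin{theorem}\label{thm:field}
For every $d$ there is a constant $c(d)$ with the following property. Let $Y$ be a K3 surface over a subfield $k\subset\C$, and let $f\colon X\dashrightarrow Y_\C$ be an isogeny of degree $d$ from a complex K3 surface. Then there is an extension $k'/k$ of degree at most $c(d)$ such that $X$ has a model over $k'$ on which $f$ is defined over $k'$.
\end{theorem}
\begin{proof}
The map $f$ is a composition of at most $\log_2d$ indecomposable isogenies between K3 surfaces. We may therefore assume that it is indecomposable. We replace $k$ by extensions of bounded degree a bounded number of times. The rational curves on $Y_\C$ are defined over the algebraic closure $\bar k\subset\C$. So are the finite \'etale covers of the complement of $B$.

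The Galois group of $k$ acts on $\Pic(Y_{\bar k})$ through a finite subgroup of $\mathrm{GL}_r(\Z)$ with $r\le20$. By Minkowski's bound, we may assume that the action is trivial. By Lemma~\ref{lem:count}(1), each of the at most $12d$ branch curves then has a bounded number of conjugates, and we may assume that all of them are defined over $k$. By Lemma~\ref{lem:count}(2), we may also assume that the isomorphism class of the \'etale cover of $(Y\setminus B)_{\bar k}$ given by $f$ is Galois invariant.

If $f$ is not Galois, then by indecomposability the cover has no nontrivial automorphisms. The cocycle condition is automatic, and the cover descends to $k$.

If $f$ is Galois, it is cyclic of prime degree. It is then obtained by adjoining a $d$-th root of a function $\varphi\in\bar k(Y)$ with divisor $\sum a_iR_i+dD$. The normalization of a branch curve is a conic, so after a quadratic extension $Y$ has a $k$-point. Every invariant divisor class then contains a divisor defined over $k$. After multiplying $\varphi$ by a $d$-th power, we may assume that $D$ is defined over $k$. By Hilbert's Theorem 90, a constant multiple of $\varphi$ lies in $k(Y)$. So the cover descends in this case too.

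In both cases the minimal smooth model of the cover is unique, so it descends to $k$ as well.
\end{proof}

\section{A sporadic isogeny of K3 surfaces of rank 18}\label{sec:example}
The example is a base change of a pencil of curves of genus two. K3 surfaces with a non-symplectic automorphism and an isotrivial pencil of this kind are studied in \cite{GP}. The point here is to choose a non-Galois base change for which the resulting surface is again birational to a K3 surface.

\subsection{K3 surfaces with an automorphism of order five}
Both surfaces in~\eqref{eq:XY} have the following form.

\begin{lemma}\label{lem:K3}
Let $c(s)=c_3s^3+c_2s^2+c_1s+c_0$ be a cubic without a triple root, and let $\lambda\ne0$. Then $z^2=c(s)\,v^5+\lambda s$ is birational to a K3 surface. The rank of its transcendental lattice is divisible by four.
\end{lemma}
\begin{proof}
In the coordinates $x=c_3v^3s$ and $y=c_3v^2z$, the equation becomes
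\begin{equation}\label{eq:Weier}
 y^2=x^3+c_2v^3x^2+c_3(c_1v^6+\lambda v)\,x+c_3^2c_0v^9 .
\end{equation}
The coefficients have degrees at most $4$, $8$ and $12$. It suffices to show that this Weierstrass model over the $v$-line, whose discriminant divisor has degree $24$, is minimal at every point.

At $v=0$, the coefficient of $x$ has a simple zero and the fiber is of type $III$. In particular, the discriminant is not identically zero. At $v=\infty$, the three coefficients vanish to orders at least $1$, $2$ and $3$. The associated cubic in Tate's algorithm is $c_3^2\,c(x/c_3)$. It has no triple root, so the fiber is of type $I_b^*$ for some $b\ge0$. Let $\zeta$ be a primitive fifth root of unity. The automorphism $(s,v,z)\mapsto(s,\zeta v,z)$ permutes the remaining fibers of~\eqref{eq:Weier} in orbits of length five. So the discriminant vanishes to order at most four at each of them, and the model is minimal there too.

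The holomorphic two-form is $dv\wedge dx/y=v\,dv\wedge ds/z$, and the automorphism multiplies it by $\zeta^2$. The rational transcendental Hodge structure is irreducible, so it is a vector space over $\Q(\zeta)$.
\end{proof}

\begin{lemma}\label{lem:rank}
The K3 surface $Y$ birational to $w^2=t(t-1)^2u^5+t$ has Picard rank 18.
\end{lemma}
\begin{proof}
Equation~\eqref{eq:Weier} reads $y^2=x\,(x^2-2u^3x+u^6+u)$. Its discriminant is $-64u^3(u^5+1)^2$, and its singular fibers are $III+5I_2+I_5^*$. By the Shioda--Tate formula, the Picard rank is at least $2+1+5+9=17$. The transcendental lattice thus has rank at most five. By Lemma~\ref{lem:K3}, its rank is four.
\end{proof}

\subsection{Construction of the isogeny}
For $P=5s^3+45s^2+15s-1$ one has the identity
\begin{equation}\label{eq:Belyi}
 P^2-64\,s^3(3s+5)^2=(25s-1)(s-1)^5 .
\end{equation}
Both sides equal $25s^6-126s^5+255s^4-260s^3+135s^2-30s+1$.

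\begin{lemma}\label{lem:Belyi}
The map $s\mapsto t=P^2/\big(64s^3(3s+5)^2\big)$ has degree six and monodromy group $S_6$. Its Galois closure is a curve of genus $49$.
\end{lemma}
\begin{proof}
By~\eqref{eq:Belyi}, the numerator and denominator are coprime. The ramification indices are $(5,1)$ over $t=1$ and $(3,2,1)$ over $t=\infty$, and they are even over $t=0$. The Riemann--Hurwitz formula then forces the indices $(2,2,2)$ over $t=0$ and leaves no other branch point. The monodromy group is transitive and contains a $5$-cycle, so it is doubly transitive. It contains a transposition, namely the cube of the local monodromy at infinity. Hence it is $S_6$. The Galois closure has Euler characteristic $720\,(\tfrac12+\tfrac15+\tfrac16-1)=-96$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
By Lemma~\ref{lem:K3}, both surfaces in~\eqref{eq:XY} are birational to K3 surfaces. For $t,u,w$ as in~\eqref{eq:map}, the identity~\eqref{eq:Belyi} gives
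\[
 (t-1)^2u^5+1=\frac{(25s-1)^2(3s+5)\,v^5}{4s}+1=\frac{z^2}{4s}\,.
\]
Multiplying by $t$, we obtain
\[
 t(t-1)^2u^5+t=\frac{P^2z^2}{256\,s^4(3s+5)^2}=w^2 .
\]
So~\eqref{eq:map} defines a rational map $f\colon X\dashrightarrow Y$. It is dominant, and $\C(X)$ is generated over $\C(Y)$ by $s$. The surfaces $X$ and $Y$ have isomorphic rational transcendental Hodge structures. By Lemma~\ref{lem:rank}, both have Picard rank 18.

Over $\C(t)$, the equation of $Y$ defines a geometrically irreducible curve of genus two. Hence $\C(t)$ is algebraically closed in $\C(Y)$, and $f$ has the same degree and monodromy group as $s\mapsto t$. By Lemma~\ref{lem:Belyi}, these are $6$ and $S_6$. In particular, $f$ is indecomposable. Its Galois closure is birational to a surface fibered in curves of genus two over a curve of genus $49$. Such a surface is of general type, so $f$ is sporadic.
\end{proof}

\end{document}
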